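\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{defi}[theorem]{Definition}
\newcommand{\TD}{{\mathbb T}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\ff}{{\mathfrak f}}
\newcommand{\fd}{{\mathfrak d}}
\newcommand{\fq}{{\mathfrak q}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\let\eps\varepsilon

\title[The cold pressure can create v\'acuum]{Finite time vacuum formation caused by the cold pressure in the barotropic quantum Navier-Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
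\renewcommand{\shorttitle}{The cold pressure can create vacuum}

\begin{document}

\begin{abstract}
A singular ``cold'' pressure $-n^{-4k}$ is often added to the compressible Navier-Stokes equations with linear density dependent viscosity, and to their quantum version, in order to control the density $n$ near zero. We show that it can have the opposite effect. On the three-dimensional torus, for all but finitely many $k\in(\frac14,\frac14+\frac1{\sqrt3})$, every viscosity and every scaled Planck constant $\eps\ge0$, there are smooth positive data for which, without any force, the density vanishes and the velocity blows up in finite time. The same holds in dimension two for $k$ slightly larger than $\frac14$. This includes parameters for which all solutions are known to be global when the cold pressure is removed. The singularity follows a smooth self-similar Euler flow, which we obtain from the Stokes phenomenon at the sonic point.
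\end{abstract}

\maketitle

\section{Introduction-Motivations}

Superfluids, Bose gases and electrons in small semiconductor devices are often described by fluid equations containing the Bohm potential. We consider the viscous model derived in \cite{BM}, in the form studied by M.~Gisclon and I.~Lacroix-Violet \cite{GLV}: for $x\in\Omega=\TD^d$ and $t>0$,
\begin{equation}\label{qns}
\left\{
\begin{array}{l}
\partial_t n+\Div(nu)=0,\\[2mm]
\displaystyle\partial_t(nu)+\Div(nu\otimes u)+\nabla\big(p(n)+p_c(n)\big)-2\eps^2n\nabla\Big(\frac{\Delta\sqrt n}{\sqrt n}\Big)=2\nu\Div(nD(u)),\\[2mm]
n|_{t=0}=n_0,\qquad u|_{t=0}=u_0 .
\end{array}\right.
\end{equation}
Here $n$ is the density, $u$ the velocity, $D(u)$ the symmetric part of $\nabla u$, $\nu>0$ the viscosity constant and $\eps\ge0$ the scaled Planck constant. The usual pressure is $p(n)=n^\gamma$, $\gamma\ge1$, and the cold pressure satisfies
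\begin{equation}\label{cold}
p_c'(n)=c_0\,n^{-4k-1}\quad\text{for }n\le1,\qquad c_0>0,\quad k>0 .
\end{equation}
Its values for $n>1$ will play no role. When $\eps=0$, \eqref{qns} is the Navier-Stokes system with the shallow water viscosity.

Weak solutions are by now well understood. In \cite{Jue}, A.~J\"ungel constructs them with test functions which vanish on the vacuum. The cold pressure was introduced by D.~Bresch and B.~Desjardins \cite{BD} because it provides bounds on negative powers of $n$. With $k>1$, it is used in \cite{GLV} to get weak solutions in the standard sense and to let $\eps$ tend to $0$. That paper also asks whether the singular pressure is needed. For the existence of weak solutions it is not: see \cite{VY,LX} for $\eps=0$ and \cite{AS,LV} for $\eps>0$.

Behind these works lies the question whether a smooth positive density can reach zero. Without cold pressure the answer is known to be negative in several cases. In \cite{HMZ2}, X.~Huang, W.~Meng and X.~Zhang prove that, for $\eps=\nu$, strong solutions with arbitrary positive data are global on $\TD^2$, and on $\TD^3$ if $1\le\gamma<7/3$. Other viscosity laws with $\eps\le\nu$ are treated in \cite{GHMZ}, and radial flows with $\eps=0$ in \cite{HMZ1,CZZ}. In the other direction, the density can become infinite in dimension three when the viscosity is constant \cite{MRRS1,MRRS2,BCG,CGSS} or a small power of $n$ \cite{CLZ}. Vacuum formation for superlinear viscosities is investigated in \cite{HL}.

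One would expect the cold pressure only to help. It does so in dimension one: if $k\ge1/4$, the energy and the Bresch-Desjardins entropy bound $n^{-1/2}$ and $\partial_x\sqrt n$ in $L^2$, hence $\log n$ in $L^\infty$. The goal of this paper is to show that this expectation is wrong in dimensions two and three, for every $\nu>0$ and $\eps\ge0$. In particular, the global regularity of \cite{HMZ2} is destroyed by adding a cold pressure with an arbitrarily small coefficient $c_0$.

The reason is that the sound speed $c=\sqrt{p_c'(n)}$ tends to infinity at vacuum. A converging rarefaction wave therefore accelerates while it empties the center. We construct such a wave with radius $(T-t)^\alpha$ and $\alpha<1/2$. This radius is much larger than the length $\sqrt{T-t}$ on which the viscous and quantum terms act, so these terms cannot stop it.

\begin{remark}
Our result requires $k<\frac14+\frac1{\sqrt3}\simeq0.83$, which is the condition for $\alpha<1/2$ in our construction. It does not reach the range $k>1$ of \cite{GLV}, where the question remains open. It shows that a positivity theorem for \eqref{qns} cannot rest on the mere singularity of $p_c$.
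\end{remark}

\begin{remark}
The strategy of perturbing a smooth self-similar Euler flow, up to finitely many unstable modes, is due to F.~Merle, P.~Rapha\"el, I.~Rodnianski and J.~Szeftel \cite{MRRS1,MRRS2}. Our weighted estimates are in the spirit of \cite{CGSS,CCSV}. The profiles of these papers do not cover negative adiabatic exponents, and the smoothness of such profiles at the sonic point is obtained in \cite{MRRS1,BCG} from a long study of Taylor coefficients, with numerical input. As in \cite{MRRS1}, we take $\alpha$ close to a value where the sonic point is a saddle-node. We then replace that study by a short argument in the complex plane, which only needs the center manifold to be non-analytic. It uses classical ideas on saddle-nodes \cite{MR,Gl}, and is related to the flapping of analytic invariant manifolds described in \cite{KS}.
\end{remark}

Section \ref{sec.results} contains the two main results, on vacuum formation and on the profile. In Section \ref{sec.estimates} we establish a priori estimates near a given profile, uniformly in $\eps$. They are used in Section \ref{sec.vacuum} to prove the first result. The profile is constructed in Section \ref{sec.profile}, which is independent of Sections \ref{sec.estimates} and \ref{sec.vacuum}.

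\section{Main results}\label{sec.results}

We write $|x|$ for the distance to the origin in $\Omega$, and we set
\[
\kappa=\frac2{4k+1},\qquad \alpha_*=\frac{\sqrt d-\kappa}{d-\kappa},\qquad \kappa_*=2\sqrt d-d .
\]
Then $k>1/4$ means $\kappa<1$, and $1/3<\alpha_*<1/2$ for $\kappa_*<\kappa\le1$. The exponents that we treat form the sets
\[
K_3=\Big(\frac14,\frac14+\frac1{\sqrt3}\Big)\setminus E,\qquad K_2=\Big(\frac14,k_2\Big),
\]
where the finite (possibly empty) set $E$ and the number $k_2>1/4$ are given by Section \ref{sec.profile}. The interval in $K_3$ corresponds to $\kappa_*<\kappa<1$.

\begin{theorem}\label{thm.vacuum}
Let $d\in\{2,3\}$ and $k\in K_d$. There is $\alpha\in(1/3,1/2)$ with the following property. Let $\nu,c_0,\eps_0,\varrho>0$, $\gamma\ge1$ and $\bar n\in(0,1)$. For every small enough $T>0$ and every $\eps\in[0,\eps_0]$, there are data $(n_0,u_0)\in C^\infty(\Omega)$, with $0<n_0<1$ and $(n_0,u_0)=(\bar n,0)$ for $|x|\ge\varrho$, such that the solution of \eqref{qns} is smooth on $\Omega\times[0,T)$ and satisfies
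\begin{equation}\label{rates}
\frac1C\le\frac{n(x,t)}{(T-t+|x|^{1/\alpha})^{\kappa(1-\alpha)}}\le C,\qquad
\frac1C\le(T-t)^{1-\alpha}\|u(t)\|_{L^\infty}\le C .
\end{equation}
The constant $C$ is independent of $\eps$ and $T$.
\end{theorem}

\begin{remark}
For $d=3$, $\eps=\nu$ and $\gamma<7/3$, the same data give a global solution without vacuum when $p_c=0$, by \cite{HMZ2}. The singularity is thus caused by the cold pressure. For $d=3$ the data can also be taken with arbitrarily small energy, see Remark \ref{rem.small}. They are selected in a finite-dimensional family, and we do not claim that the blow-up is stable.
\end{remark}

To state the second result, let $\sigma=\log n$ and $c=\sqrt{c_0}\,e^{-\sigma/\kappa}$. Keeping only the cold pressure in \eqref{qns} gives the Euler system
\begin{equation}\label{euler}
\partial_t\sigma+u\cdot\nabla\sigma+\Div u=0,\qquad\partial_tu+u\cdot\nabla u+c^2\nabla\sigma=0 .
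\end{equation}
With $\tau=T-t$, $y=x/\tau^\alpha$ and $r=|y|$, we look for a solution $(\sigma_*,u_*)$ on $\R^d$ of the form
\[
u_*=\frac x\tau\,V(r),\qquad c_*=\frac{|x|}\tau\,S(r).
\]
A dot denotes $r\,d/dr$, and we put $\omega=\alpha+V$, $Q=S^2-\omega^2$. Then \eqref{euler} becomes
\begin{equation}\label{ode}
\kappa\omega\dot S=S\big(\dot V+dV-\kappa(1+V)\big),\qquad \omega\dot V+V(1+V)=\kappa S(S+\dot S).
\end{equation}

\begin{defi}\label{def.profile}
A profile of exponent $\alpha$ is a solution of \eqref{ode} on $(0,\infty)$, with $\omega>0$, such that:
\begin{itemize}
\item[(i)] $V(|y|)$ and $|y|S(|y|)$ are smooth on $\R^d$, and the latter is positive;
\item[(ii)] for some $r_s>0$, $\dot V>0$ and $\dot Q<0$ on $(0,r_s]$, and $S<\omega$ on $(r_s,\infty)$;
\item[(iii)] $V$, $\dot S/S+1/\alpha$ and all their dot derivatives are $O(r^{-1/\alpha})$ as $r\to\infty$.
\end{itemize}
\end{defi}

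\begin{theorem}\label{thm.profile}
Let $d\in\{2,3\}$ and $k\in K_d$. There is a sequence of exponents $\alpha\in(\alpha_*,1/2)$, tending to $\alpha_*$, for which a profile exists.
\end{theorem}

\section{A priori estimates}\label{sec.estimates}

In this section and the next one we fix a profile with $1/3<\alpha<1/2$. No constant depends on $\eps\in[0,\eps_0]$ or on the small time $T$. We set
\[
\lambda=\tau^\alpha+|x|,\qquad\vartheta=\lambda^{1/\alpha},\qquad\delta=\tfrac12-\alpha,\qquad\mu=\delta/\alpha .
\]
The quantities $\lambda$ and $\vartheta$ are the local length and time scales. We write $\varphi=\cO(\lambda^p)$ if $|\nabla^j\varphi|\le C_j\lambda^{p-j}$ for all $j\ge0$. Definition \ref{def.profile} gives $c_*\approx\lambda/\vartheta$ and $e^{\sigma_*}\approx\vartheta^{\kappa(1-\alpha)}$.

Choose a small $r_0<\varrho/2$ such that $\sigma_*\le\log\bar n$ for $|x|\le2r_0$ and $\tau$ small. Let $0\le\zeta\le1$ be a smooth function supported in $|x|\le2r_0$ and equal to $1$ for $|x|\le r_0$. Our approximate solution is
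\[
\bar\sigma=\zeta\sigma_*+(1-\zeta)\log\bar n,\qquad\bar u=\zeta u_*,\qquad\bar c=\sqrt{c_0}\,e^{-\bar\sigma/\kappa}.
\]
By Definition \ref{def.profile} and \eqref{euler},
\begin{equation}\label{sizes}
\bar c\approx\lambda/\vartheta,\quad\bar u,\bar c=\cO(\lambda/\vartheta),\quad\nabla\bar\sigma=\cO(1/\lambda),\quad\partial_t\bar\sigma=\cO(1/\vartheta),\quad\partial_t\bar u=\cO(\lambda/\vartheta^2).
\end{equation}
The condition $\alpha<1/2$ gives
\begin{equation}\label{subcrit}
\frac1\lambda\le C\bar c,\qquad\frac1{\lambda^2}\le\frac\eta\vartheta+C_\eta\quad\text{for every }\eta>0 .
\end{equation}

Let $(n,u)$ be a smooth solution of \eqref{qns} with $0<n<1$, and let $\theta=\sigma-\bar\sigma$, $v=u-\bar u$. Set $a(\sigma)=c_0e^{-2\sigma/\kappa}+\gamma e^{(\gamma-1)\sigma}$. Since $2\Delta\sqrt n/\sqrt n=\Delta\sigma+\frac12|\nabla\sigma|^2$, we have
\begin{align}
&\partial_t\theta+u\cdot\nabla\theta+\Div v+v\cdot\nabla\bar\sigma=R_1,\label{eq.theta}\\
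&\partial_tv+u\cdot\nabla v+v\cdot\nabla\bar u+a(\sigma)\nabla\sigma-a(\bar\sigma)\nabla\bar\sigma
=\nu(\Delta v+\nabla\Div v)+\eps^2\nabla\Delta\theta+\mathcal V+R_2,\label{eq.v}
\end{align}
where
\[
\mathcal V=2\nu\big(D(v)\nabla\sigma+D(\bar u)\nabla\theta\big)+\eps^2\nabla\big(\nabla\bar\sigma\cdot\nabla\theta+\tfrac12|\nabla\theta|^2\big).
\]
The residuals come from the cut-off, and from the viscous term, the quantum term and the pressure $p$ of the approximate solution. By \eqref{sizes} and \eqref{subcrit},
\begin{equation}\label{residual}
R_1=\cO(\lambda^{-2}),\qquad R_2/\bar c=\cO(\lambda^{-2}).
\end{equation}

We first build the weight attached to each derivative. Choose $r_s<r_1<r_2<r_3$ such that $\dot V>0$ and $\dot Q<0$ on $(0,r_3]$. Let $\chi_1,\chi_2$ be smooth monotone functions, with $\chi_1$ going from $1$ to $0$ on $[r_2,r_3]$ and $\chi_2$ going from $0$ to $1$ on $[r_1,r_2]$, both constant on each side of these intervals. Set
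\[
g=g_1+g_2,\qquad g_1=\chi_1\frac{2\omega\dot V}{S^2},\qquad g_2=\chi_2\Big(\frac{\dot S}S+M_1r^{-1/\alpha}\Big).
\]

\begin{lemma}\label{lem.weight}
If $M_1$ is large enough, there is $c_1>0$ such that
\[
\fq:=\omega\Big(g-\frac{\dot S}S\Big)-S|g_2|-\chi_1^2\frac{\omega^2\dot V}{S^2}-\max(-\dot V,0)\ \ge\ c_1(1+r)^{-1/\alpha}=c_1\frac\tau\vartheta .
\]
\end{lemma}

\begin{proof}
For $r\le r_2$ and $M_1$ large we have $g_2\ge0$, and $\fq=-\omega\dot Q/(2S^2)+(\omega-S)g_2$. This is positive, and it tends to $\omega(0)>0$ as $r\to0$. For $r\ge r_2$ we have $\fq\ge(M_1(\omega-S)-C)r^{-1/\alpha}$ with $C$ independent of $M_1$, and $\inf_{r\ge r_2}(\omega-S)>0$.
\end{proof}

Define $\ell$ on $\Omega\times[0,T)$ by
\[
\log\ell=\zeta\Big(\log(\tau c_*)-\int_0^rg(r')\frac{dr'}{r'}\Big).
\]
Since $\dot S/S-g=-M_1r^{-1/\alpha}$ for large $r$, we have $\ell\approx\lambda$, $\nabla\log\ell=\cO(1/\lambda)$ and $|\partial_t\log\ell|\le C/\vartheta$. For $|x|\le r_0$, with $e=x/|x|$,
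\begin{equation}\label{ell}
\tau(\partial_t+\bar u\cdot\nabla)\log\ell=V-\omega\Big(g-\frac{\dot S}S\Big),\quad
\nabla\log\frac\ell{\bar c}=-\frac{g}{|x|}e,\quad
\tau\nabla\bar u=VI+\dot Ve\otimes e .
\end{equation}
We use the measure $dm=\ell^{-d-2\mu}dx$ and the quantities
\[
f_j^2=\ell^{2j}\Big(|\nabla^j\theta|^2+\frac{|\nabla^jv|^2}{\bar c^2}\Big),\quad
f_*=\frac{\eps\ell^N}{\bar c}|\nabla^{N+1}\theta|,\quad
\fd=\frac{\ell^{N+1}}{\bar c}|\nabla^{N+1}v|,\quad
\ff=f_*+\sum_{j\le N}f_j .
\]
Our norm is $\cX(t)=\|\ff\|_{L^2(dm)}$. The Sobolev and interpolation inequalities on the balls $B(x,\lambda(x)/10)$ give
\begin{gather}
f_j\le C\lambda^\mu\cX\qquad(j\le N-2),\label{sob}\\
\int\frac{f_j^2}\vartheta\,dm\le\eta\int\frac{f_N^2}\vartheta\,dm+C_\eta\int\frac{f_0^2}\vartheta\,dm\qquad(j<N,\ \eta>0).\label{interp}
\end{gather}
Finally, let $B$ be the ball $|y|<2r_3$, and let $F=(\theta,v/\bar c)$, seen as a function of $y\in B$ and $s=-\log\tau$. The following proposition reduces the control of the whole solution to that of $F$.

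\begin{proposition}\label{prop.apriori}
For every large enough $N$ there are $\eta_0,C>0$ such that, if $\cX\le\eta_0$ on $[0,t]$, then
\[
\cX(t)^2\le C\Big(\cX(0)^2+T^{2\delta}+\int_0^t\tau^{-1-2\delta}\|F\|_{L^2(B)}^2\,dt'\Big).
\]
\end{proposition}

It follows from two lemmas. We take $N\ge7$, and $\eta_0$ so small that $f_j\le1$ for $j\le N-2$. In every product below, all the factors involving $(\theta,v)$ except one can then be bounded by \eqref{sob}. With $W=\ell^{2N-d-2\mu}\bar c^{-2}$, let
\[
\cE_N=\frac12\int_\Omega W\Big(a(\sigma)|\nabla^N\theta|^2+|\nabla^Nv|^2+M_2|\nabla^{N-1}\curl v|^2+\eps^2|\nabla^{N+1}\theta|^2\Big)dx .
\]
Constants $C$ may depend on $N$, while $C_*$ denotes constants which do not. We write $\cR$ for any quantity bounded by
\[
C_*\int\frac{f_N^2+f_*^2}\vartheta\,dm+C\int\Big(\frac{(f_0+\dots+f_{N-1}+\cX\ff)\,\ff}\vartheta+\frac{(1+\ff+\fd)\,\ff}{\lambda^2}\Big)dm .
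\]

\begin{lemma}\label{lem.top}
There is $M_2$, independent of $N$, such that
\[
\frac{d\cE_N}{dt}+\frac{c_1N}2\int\frac{f_N^2+f_*^2}\vartheta\,dm+\nu\int\frac{\fd^2}{\ell^2}\,dm\le\cR .
\]
\end{lemma}

\begin{proof}
We differentiate \eqref{eq.theta}, \eqref{eq.v} and the curl of \eqref{eq.v}. The pressure terms and $\eps^2\nabla\Delta\theta$ are gradients, so they are absent from the last equation. The residuals contribute $\cR$ by \eqref{residual}.

\emph{Viscous and quantum terms.} After one integration by parts, $\nu(\Delta v+\nabla\Div v)$ contributes at most $-\nu\int\ell^{-2}\fd^2dm+\cR$. By \eqref{sizes} and \eqref{subcrit}, $|\nabla^{N-1}\mathcal V|\le C\bar c\lambda^{-N-1}\ff$, so $\mathcal V$ contributes $\cR$ after one integration by parts. With $\theta_N=\nabla^N\theta$ and $v_N=\nabla^Nv$, the two leading quantum terms give
\[
\eps^2\int W\big(v_N\cdot\nabla\Delta\theta_N-\nabla\theta_N\cdot\nabla\Div v_N\big)
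=\eps^2\int\partial_i\theta_N\big(\partial_jW\,\partial_iv_{N,j}+\partial_j(v_{N,j}\,\partial_iW)\big)=\cR .
\]
When $\nabla^{N+1}$ is applied to \eqref{eq.theta}, the terms other than $\nabla\Div v_N$, $(\partial_t+u\cdot\nabla)\nabla\theta_N$ and those of the form $\nabla u\,\nabla^{N+1}\theta$ are bounded by $C\bar c\lambda^{-N-2}(1+\ff+\fd)$. They also contribute $\cR$.

\emph{Terms carrying the factor $N$.} In the remaining terms we integrate by parts the transport and acoustic operators. The region $|x|\ge r_0$ then contributes $\cR$. Up to $\cR$, we may replace $u$ by $\bar u$ and $a(\sigma)$ by $\bar c^2$ in the coefficients. Every term is then of type $\cR$, except those where a derivative falls on $\ell^{2N}$ and the Leibniz terms in which exactly one derivative falls on $\bar u$ or $\bar c^2$.

Let $\Theta=\nabla^{N-1}\theta$, $U=\nabla^{N-1}v$ and $\partial_r=e\cdot\nabla$; the sum over the $N-1$ derivative indices is implicit. Each of the four squares in $\cE_N$ has the form $|\nabla G|^2$. By \eqref{ell}, its transport terms produce the integrand
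\begin{equation}\label{transport}
-\frac{NW}\tau\Big(\omega\Big(g-\frac{\dot S}S\Big)|\nabla G|^2+\dot V|\partial_rG|^2\Big),
\end{equation}
multiplied by $\bar c^2$, $1$, $M_2$ or $\eps^2$. The acoustic terms produce
\begin{multline}\label{acoustic}
NW\big(2\bar c^2\,\partial_j\log\ell\;\partial_i\Theta\,\partial_iU_j-\partial_i\bar c^2\,\partial_j\Theta\,\partial_iU_j\big)\\
=NW\,\partial_j\bar c^2\,\partial_i\Theta\,(\partial_iU_j-\partial_jU_i)-\frac{NW}\tau\,2Sg\,\bar c\,e_j\,\partial_i\Theta\,\partial_iU_j .
\end{multline}
In the last term, the part containing $g_2$ is at most $\frac{NW}\tau S|g_2|(\bar c^2|\nabla\Theta|^2+|\nabla U|^2)$. For the part containing $g_1$ we use that
\[
\partial_jU_i\,\partial_i\Theta-\partial_iU_i\,\partial_j\Theta\qquad\text{and}\qquad(\Div U)^2-\partial_iU_j\,\partial_jU_i
\]
are sums of Jacobians. Multiplied by the smooth coefficients at hand, which are supported in $r\le r_3$, they give $\cR$ after an integration by parts. We may therefore replace $2e_j\partial_i\Theta\,\partial_iU_j$ by $\partial_rU\cdot\nabla\Theta+\Div U\,\partial_r\Theta+O(|\nabla\Theta||\curl U|)$. By Young's inequality,
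\[
Sg_1\bar c\,\big|\partial_rU\cdot\nabla\Theta+\Div U\,\partial_r\Theta\big|
\le\max(\dot V,0)\big(\bar c^2|\partial_r\Theta|^2+|\partial_rU|^2\big)+\chi_1^2\frac{\omega^2\dot V}{S^2}\big(\bar c^2|\nabla\Theta|^2+(\Div U)^2\big),
\]
and $(\Div U)^2$ may be replaced by $\partial_iU_j\partial_jU_i\le|\nabla U|^2$. By Lemma \ref{lem.weight}, the total contribution of \eqref{transport} and \eqref{acoustic} is thus at most
\[
\cR-N\int\frac W\vartheta\Big(c_1\big(\bar c^2|\nabla\Theta|^2+|\nabla U|^2+M_2|\curl U|^2+\eps^2|\nabla^{N+1}\theta|^2\big)-C_1\bar c\,|\nabla\Theta||\curl U|\Big)dx,
\]
where $C_1$ depends neither on $N$ nor on $M_2$. We conclude by taking $M_2=(C_1/c_1)^2$.
\end{proof}

\begin{lemma}\label{lem.low}
Let $\psi=\exp\big(M_0\zeta(1+r^2)^{-1/(2\alpha)}\big)$ and $\cE_0=\frac12\int\psi f_0^2\,dm$. If $M_0$ is large enough,
\[
\frac{d\cE_0}{dt}+\int\frac{f_0^2}\vartheta\,dm\le C\tau^{-1-2\delta}\|F\|^2_{L^2(B)}+C\int\Big(\frac{\cX\ff^2}\vartheta+\frac{\ff+\ff^2}{\lambda^2}\Big)dm .
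\]
\end{lemma}

\begin{proof}
With $w=v/\bar c$, equations \eqref{eq.theta}--\eqref{eq.v} give
\[
|\partial_t\theta+\bar u\cdot\nabla\theta+\bar c\Div w|+|\partial_tw+\bar u\cdot\nabla w+\bar c\nabla\theta|\le\frac{C_*f_0+C\cX\ff}\vartheta+C\,\frac{1+\ff}{\lambda^2}.
\]
We perform the energy estimate for this symmetric system. For $r\ge2r_3$ and $|x|\le r_0$,
\[
(\partial_t+\bar u\cdot\nabla)\log\psi+\bar c\,|\nabla\log\psi|=\frac{M_0(\omega-S)}\tau\;r\frac d{dr}(1+r^2)^{-1/(2\alpha)}\le-\frac{M_0}{C_*\vartheta}.
\]
For $M_0$ large this dominates all the other terms of size $\psi f_0^2/\vartheta$. On $B$ these terms give $C\tau^{-1-2\delta}\|F\|_{L^2(B)}^2$, and for $|x|\ge r_0$ they are bounded by $C\ff^2/\lambda^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.apriori}]
Take $N$ with $c_1N/2\ge C_*+2$. By Lemma \ref{lem.top}, Young's inequality and \eqref{interp},
\[
\frac{d\cE_N}{dt}+\int\frac{f_N^2+f_*^2}\vartheta\,dm\le C_2\int\frac{f_0^2}\vartheta\,dm+C\int\Big(\frac{\cX\ff^2}\vartheta+\frac{\ff+\ff^2}{\lambda^2}\Big)dm .
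\]
Let $\cE=\cE_N+(C_2+1)\cE_0\approx\cX^2$. Adding Lemma \ref{lem.low}, we obtain a dissipation which controls $\int\ff^2\vartheta^{-1}dm$. It absorbs the term $\cX\ff^2/\vartheta$ if $\eta_0$ is small. For the other terms we use \eqref{subcrit} and
\[
\int\frac{\ff}{\lambda^2}\,dm\le\eta\int\frac{\ff^2}\vartheta\,dm+C_\eta\int\frac\vartheta{\lambda^4}\,dm,\qquad\int\frac\vartheta{\lambda^4}\,dm\le C\tau^{1-4\alpha-2\delta}=C\tau^{2\delta-1}.
\]
Hence $d\cE/dt\le C(\cE+\tau^{2\delta-1}+\tau^{-1-2\delta}\|F\|_{L^2(B)}^2)$, and Gronwall's lemma ends the proof.
\end{proof}

\section{Proof of the formation of vacuum}\label{sec.vacuum}

We now deduce Theorem \ref{thm.vacuum} from Theorem \ref{thm.profile}. We first show that the linearized flow in $B$ has only finitely many modes which do not decay fast enough. We then choose the data so as to control them.

\subsection{The linearized flow}

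Let $2r_3T^\alpha\le r_0$. In $B$, equations \eqref{eq.theta}--\eqref{eq.v} read
\begin{equation}\label{eq.F}
\partial_sF=\cL F+\mathcal G,\qquad\cL(\theta,w)=-\omega\,y\cdot\nabla(\theta,w)-rS\,(\Div w,\nabla\theta)+\mathcal M(y)(\theta,w).
\end{equation}
Here $\cL$ is the linearization of \eqref{euler} at the profile, and $\mathcal M$ is a smooth matrix. The term $\mathcal G$ contains the Euler terms which are at least quadratic in $F$, and the viscous, quantum and $p$ terms. The latter involve at most three derivatives, and carry the factors $\tau^{1-2\alpha}$, $\tau^{2-4\alpha}$ and $\tau^{2-2\alpha}$. Since $\|F\|_{H^N(B)}\le C\tau^\delta\cX$, we get
\begin{equation}\label{G}
\|\mathcal G\|_{H^{N-3}(B)}\le Ce^{-2\delta s}\qquad\text{as long as }\cX\le\eta_0 .
\end{equation}

\begin{lemma}\label{lem.linear}
For a large enough integer $j$, $\cL$ generates a strongly continuous semigroup on $H=H^j(B)$. There are $\delta'\in(\delta,2\delta)$, $\delta''>\delta'$ and a finite rank projection $\Pi$, commuting with the semigroup, such that $\|e^{s\cL}(1-\Pi)\|\le Ce^{-\delta''s}$ and the eigenvalues of $\cL$ on $\Pi H$ have real part larger than $-\delta'$.
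\end{lemma}

\begin{proof}
The system $\partial_sF=\cL F$ is symmetric hyperbolic. As $\omega>S$ on $\partial B$, the boundary terms in its energy estimates are nonpositive. Solutions in $B$ are therefore unique without boundary condition, and they exist by extension of the coefficients and the data to $\R^d$. This defines the semigroup on every $H^j(B)$, $j\ge0$.

We repeat the proof of Lemma \ref{lem.top} for this linear system, in the region $y\in B$, with $N=j$, $\nu=\eps=0$ and $a=c_*^2$. The Jacobians create no boundary term, since $\chi_1$ vanishes near $\partial B$. In $B$ we have $\vartheta\approx\tau$, and $\tau^{2\delta}\cE_j+\|F\|_{L^2}^2\approx\|F\|_H^2$. For $j$ large we obtain, after interpolation,
\[
\frac d{ds}(\tau^{2\delta}\cE_j)\le-2\tau^{2\delta}\cE_j+C\|F\|^2_{L^2},\qquad\text{so that}\qquad\|e^{s\cL}F\|_H\le Ce^{-s}\|F\|_H+Ce^{Cs}\|F\|_{L^2}.
\]
Since $H$ is compactly embedded in $L^2(B)$, the essential norm of $e^{s\cL}$ is at most $Ce^{-s}$. As $2\delta<1$, the semigroup $e^{2\delta s}e^{s\cL}$ is quasi-compact. By \cite[Theorem V.3.1]{EN}, it is the direct sum of a finite-dimensional semigroup and an exponentially decaying one. It remains to choose $\delta'\in(\delta,2\delta)$ such that no eigenvalue of $\cL$ has real part $-\delta'$.
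\end{proof}

\subsection{Choice of the initial data}

Fix $N\ge j+3$ as in Proposition \ref{prop.apriori}. We decrease $\eta_0$ so that $\cX\le\eta_0$ implies $n\le\sqrt{\bar n}<1$.

We use the classical local theory for \eqref{qns}. For $\eps=0$ the system is symmetrizable hyperbolic-parabolic \cite{Ka}. For $\eps>0$ it is a semilinear parabolic system for $(\nabla\sigma,u)$, whose principal symbol has the eigenvalues $-\nu|\xi|^2$ and $-(\nu\pm\sqrt{\nu^2-\eps^2})|\xi|^2$. In both cases, smooth data with $0<n_0<1$ give a unique smooth solution. It depends continuously on the data, and it persists as long as $(\sigma,u)$ is bounded in $H^N$ and $n$ stays away from $1$.

Equip $\Pi H$ with a scalar product such that $\langle(\cL+\delta')b,b\rangle\ge c_2|b|^2$ with $c_2>0$. The restrictions of $C_c^\infty(\R^d)$ functions are dense in $H$, so there is a linear map $J:\Pi H\to C_c^\infty(\R^d;\R^{1+d})$ with $\Pi(Jb|_B)=b$. For $|b|\le1$ we take the data
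\[
(\theta,v/\bar c)(x,0)=T^{\delta'}(Jb)(x/T^\alpha).
\]
Then $\cX(0)\le CT^{\delta'-\delta}$, and $\beta(s)=e^{\delta's}\Pi F(s)$ starts from $b$.

Consider a time interval $[0,t]$ on which $\cX\le\eta_0$ and $|\beta|\le1$. Duhamel's formula, \eqref{G} and Lemma \ref{lem.linear} give $\|(1-\Pi)F\|_H\le Ce^{-\delta's}$, hence $\|F\|_H\le C\tau^{\delta'}$. By Proposition \ref{prop.apriori},
\[
\cX^2\le C\big(T^{2(\delta'-\delta)}+T^{2\delta}\big)\le\eta_0^2/4
\]
if $T$ is small. Thus the solution exists and satisfies $\cX\le\eta_0/2$ as long as $t<T$ and $|\beta|\le1$. Moreover, when $|\beta|=1$,
\[
\frac12\frac d{ds}|\beta|^2\ge c_2-CT^{2\delta-\delta'}>0 .
\]
Suppose that, for every $b$, $|\beta|$ reaches $1$ before time $T$. By the last inequality, the first such time is a continuous function of $b$. The value of $\beta$ at this time then defines a continuous retraction of the unit ball of $\Pi H$ onto its boundary, which contradicts Brouwer's theorem.

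For some $b$, the solution therefore exists on $[0,T)$ with $\cX\le\eta_0$. By \eqref{sob},
\[
|\log n-\bar\sigma|+\frac{|u-\bar u|}{\bar c}\le C\lambda^\mu\cX ,
\]
and $\sup\cX$ tends to $0$ with $T$. Since $e^{\bar\sigma}\approx\vartheta^{\kappa(1-\alpha)}$ and $\|\bar u\|_{L^\infty}\approx\|\bar c\|_{L^\infty}\approx\tau^{\alpha-1}$, this gives \eqref{rates} and proves Theorem \ref{thm.vacuum}.\qed

\begin{remark}\label{rem.small}
Let $d=3$ and $0<l<1$. The flow $(\sigma_*,u_*)$ evaluated at $(x/l,\tau/l)$ is again given by a profile, for which $r_0$ can be replaced by $lr_0$. The functions $\lambda^{-2}$ and $\lambda^{-(2-\kappa)(1-\alpha)/\alpha}$ are integrable uniformly in $\tau$, since $\alpha>\alpha_*$. Hence the corresponding data, for $T$ small, satisfy
\[
\int_{|x|\le2lr_0}\big(n_0|u_0|^2+n_0^{-4k}+|\nabla\sqrt{n_0}|^2\big)dx\le Cl .
\]
Their energy and Bresch-Desjardins entropy relative to $(\bar n,0)$ are thus arbitrarily small.
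\end{remark}

\section{Construction of the profile}\label{sec.profile}

In this section we prove Theorem \ref{thm.profile}. Let $0<\kappa\le1$ and $0<\alpha<1$. We use $Z=S^2=Q+\omega^2$ and the following polynomials in $V$:
\[
A=(d-\kappa)V-\kappa,\qquad q=A+\kappa\omega=dV-\kappa(1-\alpha),\qquad P=\omega q-V(1+V).
\]
System \eqref{ode} is equivalent to
\begin{equation}\label{ode2}
Q(\dot V+q)=-\omega P,\qquad\kappa\omega\dot Z=2Z(\dot V+A).
\end{equation}
Off the sonic line $Q=0$ it implies
\begin{equation}\label{ZQ}
\dot Z=-2Z\Big(1+\frac P{\kappa Q}\Big),\qquad\dot Q=-2(Q+\pi_0)-2\,\frac{1-\kappa}\kappa\,\frac{ZP}Q,
\end{equation}
where $\pi_0=\omega^2-V(1+V)=\alpha^2-(1-2\alpha)V$.

Let $V_0>0$ be the root of $q$, and $V_1=\kappa/(d-\kappa)$ the root of $A$. The quadratic $P$ has leading coefficient $d-1$, is positive at $-\alpha$, and is negative at $0$ and $V_0$. Its roots thus satisfy $-\alpha<V_-<0<V_0<V_+$. Moreover
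\[
P(V_1)=\kappa\big((\alpha+V_1)^2-(\alpha_*+V_1)^2\big).
\]
Hence $V_+=V_1$ for $\alpha=\alpha_*$, and $V_+<V_1$ for $\alpha>\alpha_*$. When $\alpha=\alpha_*$, we have $P'(V_1)=(\sqrt d-1)(d+\kappa)/(d-\kappa)$.

The profile will cross the sonic line at $V=V_+$. Near this point we use the unknown $z=-\dot V/A$, as a function of $V$. With $L=\dot V+q=\kappa\omega+A(1-z)$, \eqref{ode2} becomes
\begin{equation}\label{graph}
Z=\mathcal Z(V,z):=\omega^2-\frac{\omega P}L,\qquad\frac{dZ}{dV}=\frac{2Z}{\kappa\omega}\Big(1-\frac1z\Big).
\end{equation}
Since $\partial_z\mathcal Z=-\omega AP/L^2$, this is the scalar equation
\begin{equation}\label{scalar}
AP\,\frac{dz}{dV}=\frac{L^2}\omega\Big(\partial_V\mathcal Z-\frac{2\mathcal Z}{\kappa\omega}\Big(1-\frac1z\Big)\Big).
\end{equation}
For $\alpha=\alpha_*$ and $V=V_1$, its right-hand side equals
\begin{equation}\label{base}
2\kappa\omega^2\Big(\frac1z-\frac1{z_*}\Big),\qquad z_*=\frac{2\omega}{P'+2(1-\kappa)\omega}>0,
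\end{equation}
and at $z=z_*$ the slope given by \eqref{graph} is $dQ/dV=-P'/\kappa<0$.

\subsection{The subsonic part}

In the variables $V$ and $\upsilon=1/Z$,
\[
\dot V=-q-\frac{\omega P\upsilon}{1-\omega^2\upsilon},\qquad\dot\upsilon=2\upsilon+\frac{2P\upsilon^2}{\kappa(1-\omega^2\upsilon)} .
\]
The point $(V_0,0)$ is a saddle with eigenvalues $-d$ and $2$. We call \emph{central orbit} the branch $\upsilon>0$ of its unstable manifold. This manifold is analytic, it depends smoothly on $(\alpha,\kappa)$, and the flow on it is analytically linearizable. Hence $V$ and $\upsilon$ are analytic functions of $r^2$ near $0$, and $\upsilon/r^2$ has a positive limit. This gives property (i) near $y=0$. As $P(V_0)<0$, we have $dV/d\upsilon>0$ at the saddle, so $\dot V>0$ and $\dot Q<0$ for small $r$.

\begin{lemma}\label{lem.central}
Let $\alpha=\alpha_*$. Along the central orbit, $Q>0$, $\dot V>0$ and $(V,z)\to(V_1,z_*)$.
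\end{lemma}

\begin{proof}
Multiplying the vector field by $Q$ gives $V'=-qQ-\omega P$ and $Z'=-\frac2\kappa Z(\kappa Q+P)$. The orbit starts in the region $\{V_0<V<V_1,\ 0<Q<-\omega P/q\}$, where $V'>0$. On the upper boundary, $V'=0$ and $\omega(\kappa Q+P)=-AQ>0$, so $Q'<0$. On the lower boundary, $Q'>0$ if $\kappa<1$, and this boundary is invariant if $\kappa=1$. The orbit thus stays in the region. As $V$ is monotone, it converges to the only equilibrium in the closure of the region, $(V,Q)=(V_1,0)$.

This equilibrium has one negative eigenvalue, with direction $dQ/dV=2\omega(1-\kappa)/\kappa$, and a zero eigenvalue, with direction tangent to $\kappa Q+P=0$. Locally, the strong stable manifold does not meet the region: its slope is positive if $\kappa<1$, and it lies in $Q=0$ if $\kappa=1$. So the orbit is tangent to the center direction. Therefore $L=-\omega P/Q\to\kappa\omega$, that is, $Az\to0$ and $Pz\to0$. The right-hand side of \eqref{scalar} is then $2\kappa\omega^2\big((1+o(1))/z-1/z_*+o(1)\big)$. Since $z>0$, $AP>0$ and $\int^{V_1}dV/(AP)=\infty$, we get $z\to z_*$.
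\end{proof}

\begin{lemma}\label{lem.monotone}
Let $\alpha=\alpha_*$. If $\kappa=1$, or if $d=3$ and $\kappa_*<\kappa<1$, then $\dot Q<0$ along the central orbit.
\end{lemma}

\begin{proof}
For $\kappa=1$ we have $\pi_0=(1-2\alpha)(V_1-V)>0$, and the claim follows from \eqref{ZQ}.

Let $d=3$, so that $\kappa_*=2\sqrt3-3$. Put $\epsilon=1-\kappa$; both $\epsilon$ and $\kappa-\kappa_*$ lie in $(0,0.536)$. Define $X,Y,x,w,\beta$ by
\[
V=V_1(1-X),\quad Y=(3-\kappa)^2Q,\quad x=\kappa X,\quad w=\sqrt3-x,\quad\beta=(\sqrt3-1)(3+\kappa)-2x .
\]
Along the orbit, $X$ decreases from $1/\sqrt3$ to $0$, $Y$ starts from $+\infty$, and \eqref{ode2}--\eqref{ZQ} read
\[
-\dot X=\frac{w\beta X}Y-\sqrt3+3X,\qquad-\frac12\dot Y=\Phi(X,Y):=Y+3\epsilon+(\kappa-\kappa_*)x-\epsilon\beta X\Big(1+\frac{w^2}Y\Big).
\]

\emph{Step 1: $Y>(1+\epsilon)X$.} We have $\beta\ge1.77+0.42\,\epsilon$ and $\sqrt3\,w\ge2+\epsilon$. Hence $h=w\beta/(1+\epsilon)-\sqrt3$ satisfies $\sqrt3(1+\epsilon)h\ge0.54-0.39\,\epsilon>0.3$. On the line $Y=(1+\epsilon)X$ we have $-\dot X=h+3X$ and
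\[
\Phi=X\big(1+\epsilon+\kappa(\kappa-\kappa_*)-\epsilon(\beta-\sqrt3\kappa)\big)-\epsilon wh\le(1.54+\epsilon)X .
\]
Since $h\ge\sqrt3Xh$, we get $\dot Y-(1+\epsilon)\dot X\ge(0.3-0.08)X>0$ there. So the orbit cannot reach this line.

\emph{Step 2.} Suppose that $\Phi$ vanishes along the orbit. At its first zero, $\dot Y=0$ and $\dot X<0$, so $\partial_X\Phi\ge0$. Together with $\Phi=0$ and $Y>X$, this gives
\[
1-\frac{2x}\beta-\frac{2xw}{Y+w^2}\le\frac{(\kappa-\kappa_*)x}{Y+3\epsilon+(\kappa-\kappa_*)x}\le\frac{0.536}{1.536}<0.35 .
\]
If $x\le0.27$, then $\beta\ge1.99$ and $w\ge1.46$, and the left-hand side exceeds $0.35$. Hence $x>0.27$, so that $\beta\le2.39-0.73\,\epsilon$ and $w^2\le2.14$. As $\Phi$ increases with $Y$, Step 1 gives $\Phi(X,(1+\epsilon)X)<0$, which implies
\[
(1+\epsilon)X(1+\epsilon-\epsilon\beta)<\epsilon\big(\beta w^2-3(1+\epsilon)\big).
\]
The right-hand side is at most $\epsilon(2.12-4.56\,\epsilon)<0.25$. The left-hand side is at least
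\[
0.27\,\frac{1+\epsilon}{1-\epsilon}\,(1-1.39\,\epsilon+0.73\,\epsilon^2)\ge0.27 .
\]
This contradiction ends the proof.
\end{proof}

\subsection{The sonic point}

Fix $\kappa_0\in(0,1]$, and let $z_*$ be the corresponding value in \eqref{base}. We consider parameters $(\alpha,\kappa)$ close to $(\alpha_*(\kappa_0),\kappa_0)$, with $\alpha\ge\alpha_*(\kappa)$. With $\xi=V-V_+$ and $\eta=V_1-V_+\ge0$, \eqref{scalar} takes the form
\begin{equation}\label{normal}
\xi(\xi-\eta)\frac{dz}{d\xi}=f(\xi,z)=-\Gamma(z-z_*)+f_1(\xi,z).
\end{equation}
The function $f$ is holomorphic in all variables and parameters, and $\Gamma>0$ is the value of $-\partial_zf$ at the base point. Let $\mathbb D=\{|z-z_*|\le\rho\}$, with $\rho$ small. For small $\xi$ and nearby parameters, we have on $\mathbb D$
\begin{equation}\label{small}
|f_1|\le\Gamma\rho/2,\qquad|\partial_zf_1|\le\Gamma/4 .
\end{equation}
We may also assume that real solutions with values in $\mathbb D$ satisfy $z>0$, $L>0$ and $dQ/dV<0$.

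Introduce the complex time $w$ by $\xi=\eta/(1-e^{\eta w})$, or $\xi=-1/w$ if $\eta=0$. Then \eqref{normal} becomes $dz/dw=f(\xi(w),z)$. On the simply connected set
\[
\mathcal U=\{0\le\im w\le\pi/\eta,\ |\re w|+\im w\ge R\}
\]
we have $|\xi|\le C(\eta+1/R)$, so \eqref{small} holds there if $R$ is large. The half-line $w\ge R$ corresponds to $\xi<0$. For $\eta>0$, the line $\im w=\pi/\eta$ corresponds to $0<\xi<\eta$. In both cases $\xi\to0$ as $\re w\to+\infty$. By \eqref{small}, $\mathbb D$ is invariant when $w$ moves horizontally to the right.

Each point of $\mathcal U$ can be reached from $\re w=-\infty$ by a path in $\mathcal U$ with slope at most $1$ in absolute value. Therefore
\[
\phi(w)=z_*+\int_{-\infty}^we^{-\Gamma(w-w')}f_1(\xi(w'),\phi(w'))\,dw'
\]
is the fixed point equation of a contraction, on the continuous functions $\mathcal U\to\mathbb D$ which are holomorphic inside. Its solution $\phi$ solves \eqref{normal}. It is real for $w\le-R$ and on the line $\im w=\pi/\eta$. The value $\phi(R)$ can be computed by iteration on the fixed path from $-\infty+iR$ to $iR$ to $R$. So it is continuous in $(\alpha,\kappa)$ up to $\eta=0$, and analytic in $\kappa$ when $\alpha=\alpha_*(\kappa)$.

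We call $\kappa$ \emph{exceptional} if, for $\alpha=\alpha_*(\kappa)$, \eqref{normal} has a solution which is holomorphic at $\xi=0$.

\begin{lemma}\label{lem.stokes}
For $\alpha=\alpha_*(\kappa)$, $\phi(R)$ is real if and only if $\kappa$ is exceptional. The value $\kappa=1$ is not exceptional, and $[\kappa_*,1]$ contains only finitely many exceptional values.
\end{lemma}

\begin{proof}
If $\phi(R)$ is real, then $\phi$ is real for $w\ge R$. By reflection it extends to a bounded holomorphic function near $w=\infty$, so it is holomorphic at $\xi=0$. Conversely, by \eqref{small} there is only one solution in $\mathbb D$ near $w=-\infty$ on the real axis. A holomorphic solution thus coincides with $\phi$. Being real for $\xi>0$, it is real for $\xi<0$, and $\phi(R)$ is real.

The exceptional set is therefore locally the zero set of a real-analytic function on $(0,1]$, up to and including $\kappa=1$. It remains to show that it does not contain $1$.

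Otherwise, for $\kappa=1$, $Q$ is a holomorphic function of $V$ near $V_1$ with nonzero derivative. So $X=V_1-V=\sum_{j\ge1}x_jQ^j$ is a convergent series. Let $\omega_1=\omega(V_1)$ and $P_1=P'(V_1)$, which are positive. By \eqref{ZQ}, $\dot V=2(Q+(1-2\alpha)X)\,dX/dQ$. Also $q=\omega-(d-1)X$ and $-P=P_1X-(d-1)X^2$. The first equation of \eqref{ode2} becomes
\[
P_1X=Q+(d-1)X^2+\frac Q{\omega_1-X}\Big(2Q\frac{dX}{dQ}-(d-1)X+2(1-2\alpha)X\frac{dX}{dQ}\Big).
\]
Since $d\le3$ and $\alpha<1/2$, induction shows that all $x_j$ are nonnegative, that $x_1,x_2>0$, and that $P_1\omega_1x_{j+1}\ge(2j-2)x_j$. The series diverges, a contradiction.
\end{proof}

From now on $\kappa_0$ is not exceptional and satisfies the assumption of Lemma \ref{lem.monotone}. By Lemma \ref{lem.central}, we can choose $R$ so large that, for the base parameters, the central orbit lies in the interior of $\mathbb D$ at $w=R$. This remains true for nearby parameters, as do the inequalities $\dot V>0$, $\dot Q<0$ before that point and the condition $\im\phi(R)\ne0$. For $w\ge R$ the central orbit is then a real solution $z_c(w)\in\mathbb D$, along which $\dot V>0$ and $\dot Q<0$. We fix $\kappa<1$ close or equal to $\kappa_0$.

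\begin{proposition}\label{prop.smooth}
There is a sequence $\alpha\downarrow\alpha_*(\kappa)$ for which $z_c$ extends analytically across $\xi=0$, with $z_c<\phi$ for small $\xi>0$.
\end{proposition}

\begin{proof}
Let $\alpha>\alpha_*$, so that $\eta>0$. Let $z_0\in\mathbb D$ be the zero of $f(0,\cdot)$, and set $\Gamma_0=-\partial_zf(0,z_0)$ and $\Lambda=\Gamma_0/\eta$. As $\re w\to+\infty$ in $\mathcal U$, $\xi$ decays exponentially, and solutions in $\mathbb D$ converge exponentially to $z_0$. The difference $\Delta$ of two of them satisfies $d\Delta/dw=(-\Gamma_0+O(e^{-c'\re w}))\Delta$ with $c'>0$. Hence $e^{\Gamma_0w}\Delta$ has a limit, independent of $\im w$, which is zero only if $\Delta\equiv0$. Define
\[
\mathcal C(\alpha)=\lim_{w\to+\infty}e^{\Gamma_0w}(\phi-z_c)(w).
\]
This is a continuous function of $\alpha>\alpha_*$, by dominated convergence in the integrated equation for $\Delta$. On $w\ge R$, the solutions $\phi$ and $\bar\phi$ are distinct and $z_c$ is real. Therefore $\im\mathcal C\ne0$, and $\mathcal C$ has a continuous bounded argument. On the other hand $\Lambda\to\infty$ as $\alpha\downarrow\alpha_*$. So there is a sequence $\alpha\downarrow\alpha_*$ for which
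\[
\mathcal Ce^{-i\pi\Lambda}\in(0,\infty).
\]

Take such an $\alpha$. Since $\mathcal C$ is not real, $\Lambda$ is not an integer. Near $\xi=0$, \eqref{normal} has the form $\xi\,dz/d\xi=\Lambda(z-z_0)+O(|\xi|+|z-z_0|^2)$. By the Briot-Bouquet theorem, such an equation with $\Lambda\notin\mathbb N$ has a unique holomorphic solution $z_h$ with $z_h(0)=z_0$; it is real for real $\xi$. Let $\mathcal C_1$ and $\mathcal C_2$ be the limits of $e^{\Gamma_0w}(\phi-z_h)$ and $e^{\Gamma_0w}(z_c-z_h)$. Then $\mathcal C=\mathcal C_1-\mathcal C_2$, and $\mathcal C_2$ is real.

On the line $\im w=\pi/\eta$, the function $\phi-z_h$ is real and equivalent to $\mathcal C_1e^{-i\pi\Lambda}e^{-\Gamma_0\re w}$. So $\mathcal C_1e^{-i\pi\Lambda}$ is real, and then so is $\mathcal C_2e^{-i\pi\Lambda}$. As $\sin\pi\Lambda\ne0$, we get $\mathcal C_2=0$, that is, $z_c=z_h$. Finally $\mathcal C_1e^{-i\pi\Lambda}>0$, which means that $z_h<\phi$ for small $\xi>0$.
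\end{proof}

\subsection{The supersonic part}

Let $\alpha<1/2$ be given by Proposition \ref{prop.smooth}. Since $\dot V=-Az_c(V)$ is analytic and positive at $V_+$, the central orbit crosses the sonic line analytically at a finite radius $r_s$. We have $\dot V>0$ and $\dot Q<0$ on $(0,r_s]$. We now follow the orbit for $r>r_s$, in three phases.

\emph{First phase.} As long as $\dot V>0$ and $V<V_1$, we have $0<z<\phi$, hence $L>0$ and $Q=-\omega P/L<0$. By \eqref{scalar} and \eqref{base}, $\partial_zf$ is bounded above by a negative constant for $0<z\le z_*+\rho$ and small $\xi$, if the parameters are close enough to the base ones. So $\phi-z$ would tend to infinity if $V$ tended to $V_1$, that is, as $\re w\to-\infty$. This is impossible. Nor can $V$ increase forever to a limit smaller than $V_1$: then \eqref{ode2} would give $Z\to0$, whereas $Z=\mathcal Z(V,z)$ is close to $\omega^2$. Hence $\dot V$ vanishes at a point where $V_+<V<V_1$ and $Q<0$.

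\emph{Second phase.} At any such point, $\dot Q=\dot Z<0$ and $\ddot V=\omega P\dot Q/Q^2<0$. So from then on $\dot V<0$, as long as $V>V_+$. During this phase $Z$ decays exponentially in $\log r$, by \eqref{ode2}. Moreover
\[
\dot Q=2\Big(\frac Z{\kappa\omega}-\omega\Big)\dot V+\frac{2ZA}{\kappa\omega}<0\qquad\text{if }-(1-\kappa)\omega^2<Q<0,
\]
so $Q$ stays below a negative constant.

\emph{Third phase.} If $V$ reaches $V_+$, it then remains in $[V_-,V_+]$, because $\dot V=-q$ points inwards at both ends. There $P\le0$, so \eqref{ZQ} gives $\dot Z\le-2Z$ and $\dot Q\le-2(Q+\pi_0)$. Since $\pi_0\ge\pi_0(V_1)>(1-\kappa)(\alpha_*+V_1)^2>0$, $Q$ again stays below a negative constant.

The solution is thus defined for all $r$, with $\omega>0$, $0<S<\omega$ for $r>r_s$, and $Z\to0$. Then $\dot V=-V(1+V)/\omega+O(Z)$, so $V\to0$. Near $(V,S)=(0,0)$, system \eqref{ode} is analytic with linear part $-\frac1\alpha I$, and $\dot S/S$ is an analytic function equal to $-1/\alpha$ at the origin. This gives (iii), so we have obtained a profile.

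For $d=3$ we take $\kappa=\kappa_0$, any non-exceptional value in $(\kappa_*,1)$; the exceptional values define $E$. For $d=2$ we take $\kappa_0=1$ and any $\kappa<1$ close enough to $1$, which defines $k_2$. This proves Theorem \ref{thm.profile}.\qed

\end{document}
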